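# Prime Values of Quadratic Polynomials over Number Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field, and let $F$ be an irreducible quadratic polynomial over its ring of integers, with no fixed prime divisor and with at least two essential variables. We prove that $F$ represents infinitely many prime elements, with the frequency predicted by the Bateman–Horn conjecture. We also solve the Hardy–Littlewood problem over $K$: every totally positive integer of large norm is the sum of a totally positive prime element and two squares. The results are unconditional and place no restriction on $K$.

**Contents.** 1. Introduction. 2. Proof of the degenerate cases. 3. Proof of the generic case. 4. Preliminary lemmas. 5. Divisors of shifted prime elements. 6. Further questions.

## 1. Introduction

### 1.1. Primes represented by quadratic polynomials

Bunyakovsky's conjecture predicts that an irreducible integer polynomial with no fixed prime divisor takes infinitely many prime values. Bateman and Horn [BH] made this quantitative; see [AW] for the multivariate version and its known cases. In one variable, both conjectures are open in degree 2.

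With more variables the situation is better. Hardy and Littlewood [HL] conjectured an asymptotic formula for the number of solutions of
$$N=p+x^2+y^2.$$
Hooley [Ho] proved it under GRH, and Linnik [Li] proved it unconditionally. Elliott and Halberstam [EH] observed that the Bombieri–Vinogradov theorem can replace GRH in Hooley's argument. Other binary forms were treated by Bredikhin and Linnik [BL], and polynomials in three or more variables by Pleasants [Pl]. The general polynomial in two variables was handled by Iwaniec [Iw].

**Theorem (Iwaniec).** *Let $F\in\mathbb Z[x,y]$ be irreducible of degree 2, unbounded above, with no fixed prime divisor and with linearly independent partial derivatives. Then $F$ represents infinitely many primes.*

For refinements and related results over $\mathbb Q$ see [Fo, BFI, ABL]. Recently Jiang, Lau and Lü [JLL] counted the primes $x^2+y^2+1$ without multiplicity.

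### 1.2. Prime elements of a number field

Let $K$ be a number field of degree $n$ with ring of integers $\mathcal O$. An element of $\mathcal O$ is *prime* if it generates a nonzero prime ideal. All of the questions above make sense for prime elements.

The linear theory is well developed. Mitsui [Mi] counted prime elements in residue classes, bounded gaps were obtained in [CHLPT], and Kai [Ka2] treated systems of linear forms. Huxley [Hu2] proved a Bombieri–Vinogradov theorem for prime ideals. Hinz [Hi] proved one for prime elements, whose level of distribution is $1/2$ for totally real fields and depends on the number of complex places in general.

In degree 2, a homogeneous binary form is essentially a norm form, so it can be handled by Mitsui's theorem in a quadratic extension. This does not work for $x^2+y^2+1$. To our knowledge, the theorems of Linnik and Iwaniec have not been available over a general number field.

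### 1.3. A sieve model

Put $\vartheta(\alpha)=\log \mathrm N\alpha$ if $\alpha$ is a prime element, and $\vartheta(\alpha)=0$ otherwise. Here $\mathrm N$ is the absolute norm. The mean value of $\vartheta$ is $1/\rho$, where $\rho$ is the residue of $\zeta_K$ at 1. Taking account of the primes dividing a positive integer $m$ leads to the model
$$\Lambda_m(\alpha)=\frac1\rho\prod_{\mathfrak p\mid m}\Big(1-\frac1{\mathrm N\mathfrak p}\Big)^{-1}\mathbf 1_{(\alpha,m)=1}.$$
For $F\in\mathcal O[x_1,\dots,x_k]$, let $\omega(\mathfrak p)$ be the proportion of points of $(\mathcal O/\mathfrak p)^k$ at which $F$ vanishes. The model predicts that $\vartheta(F(v))$ has mean value $\mathfrak S(F)/\rho$, where
$$\mathfrak S(F)=\prod_p\prod_{\mathfrak p\mid p}\frac{1-\omega(\mathfrak p)}{1-1/\mathrm N\mathfrak p}.$$
This is the Bateman–Horn conjecture over $K$.

### 1.4. Main results

We call a polynomial $F\in\mathcal O[x_1,\dots,x_k]$ of degree 2 *admissible* if it is irreducible over $K$, no prime ideal divides all of its values, and it is not a polynomial in a single linear form. We normalize volume on $K_\infty=K\otimes\mathbb R$ so that $\mathcal O$ has covolume 1.

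**Theorem 1.1.** *Every admissible polynomial represents infinitely many pairwise non-associate prime elements.*

**Remark.** The first two conditions of admissibility are those of Bunyakovsky's conjecture. The third removes only the one-variable problem, such as $x^2+1$.

**Theorem 1.2.** *Let $F$ be admissible, and let $\mathcal B\subset K_\infty^k$ be a bounded convex set with nonempty interior. Then $\mathfrak S(F)$ converges to a positive number, and as $T\to\infty$,*
$$\sum_{v\in\mathcal O^k\cap T\mathcal B}\vartheta(F(v))\sim\frac{\mathfrak S(F)}\rho\operatorname{vol}(\mathcal B)\,T^{kn}.\tag{1.1}$$

**Remark.** This includes $F=xy+1$, where the natural moduli are as large as the square root of the primes. We nevertheless use no information beyond the Bombieri–Vinogradov range.

**Theorem 1.3.** *Every totally positive $\nu\in\mathcal O$ of sufficiently large norm can be written as $\nu=\varpi+x^2+y^2$, with $x,y\in\mathcal O$ and $\varpi$ a totally positive prime element. If $K$ is totally real of discriminant $d_K$, then as $\mathrm N\nu\to\infty$ the sum over all such representations satisfies*
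$$\sum\log\mathrm N\varpi\sim\frac{\pi^n}{\rho\,d_K}\,\mathfrak S(\nu-x^2-y^2)\,\mathrm N\nu .$$

Two degenerate types of polynomial are treated in Section 2. For all others we expand the number of representations by a binary form in Hecke characters, which separates the problem from the class group and the units.

The resulting divisor sums are split according to Hooley's plan [Ho]. Divisors near the square root are controlled by Plancherel's formula, as in work on Hooley's $\Delta$-function (see [BT]). The cuspidal terms are bounded in absolute value, an idea used by Holowinsky [Hol] and, for binary quadratic forms, by Woo [Wo]. Both bounds use the familiar factorization into small and large primes, as in Shiu [Sh].

### 1.5. Notation and conventions

On $K_\infty^k$, $\|\cdot\|$ is the largest absolute value of a coordinate at an infinite place. We write $\tau$ and $\varphi$ for the divisor and Euler functions on ideals, and $e(t)=e^{2\pi it}$. Throughout, $T$ is large and
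$$X=T^{2n},\quad \mathcal L=\log X,\quad u=\frac{\log\mathcal L}{\sqrt{\log\log\mathcal L}},\quad z=X^{1/u},\quad P=\prod_{p\le z}p.$$
For fixed $A,c>0$ we then have
$$c^u=\mathcal L^{o(1)},\qquad u^{-cu}\ll\mathcal L^{-A},\qquad \log z=\mathcal L^{1-o(1)}.\tag{1.2}$$
An ideal is *smooth* if all its prime factors divide $P$. An ideal or element is *rough* if it is coprime to $P$. We put
$$f=\vartheta-\Lambda_P,$$
and extend $f$ by zero to $K$.

Implied constants may depend on $K$ and on fixed polynomials, regions and weights. They never depend on $T$, on $\nu$, or on the shift $\kappa$ of Section 3.

We use two elementary facts freely. An integral ideal has $O(\mathcal L^n)$ generators with $\|\alpha\|\ll T^2$. A nonconstant polynomial of degree at most 2 takes a given value at $O(T^{(k-1)n})$ points $v\in\mathcal O^k$ with $\|v\|\ll T$. In particular, Theorem 1.2 implies Theorem 1.1.

## 2. Proof of the degenerate cases

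### 2.1. Normal forms

Write $x'=(x_3,\dots,x_k)$. By completing squares, an invertible affine change of variables over $K$ brings an admissible $F$ to one of the following shapes.

- The *norm form case*: $F=G(x_1,x_2)$, with $G$ an anisotropic quadratic form.
- The *parabolic case*: $F=\lambda x_1^2+x_2$, with $\lambda\in K^\times$.
- The *generic case*: $F=G(x_1,x_2)+F_2(x')$, with $G$ a nondegenerate quadratic form and $F_2$ a nonzero polynomial, possibly constant.

In the new coordinates, the original lattice is a finite union of cosets of $(m\mathcal O)^k$ for some positive integer $m$.

The next lemma is proved in Section 4.

**Lemma 2.1.** *Let $F$ be a fixed admissible polynomial, or let $F=\nu-x_1^2-x_2^2$ with $\nu\in\mathcal O$ and $0<\|\nu\|\ll T^2$. Then $\mathfrak S(F)$ converges, $\mathfrak S(F)\ge\mathcal L^{-o(1)}$, and the following hold.*

1. *Formula (1.1) is true with $\Lambda_P$ in place of $\vartheta$.*
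2. *Fix a finite set of rational primes. Let $m$ be composed of these primes, and let $\mathcal C$ be bounded and convex with nonempty interior. For $T$ large in terms of $m$ and $\mathcal C$,*
$$\sum_{\substack{v\in T\mathcal C\\ v\equiv v_0\ (m)}}(\vartheta+\Lambda_P)(F(v))\ll\mathfrak S(F)\,\frac{\operatorname{vol}(\mathcal C)}{m^{kn}}\,T^{kn},$$
*with an implied constant independent of $m$, $v_0$ and $\mathcal C$.*

By part 2, we may alter a bounded weight on finitely many sets of the form (box) × (residue class), of total measure $\epsilon$, at a cost of $O(\epsilon\,\mathfrak S(F)T^{kn})$. In proving (1.1) we may therefore replace $\mathcal B$ by boxes in the new coordinates, smooth their indicator functions, and remove small neighbourhoods of compact null sets.

### 2.2. The norm form case

Here $F=\lambda N_{E/K}(\xi)$, where $E/K$ is a quadratic extension and $\xi$ is a polynomial of degree 1 over $E$ in the original variables. Let $\mathfrak A$ be the fractional ideal generated by the coefficients of $\xi$. The coefficients of $F$ generate $\mathcal O$, so Gauss's lemma gives
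$$F(v)\mathcal O=N_{E/K}\big(\xi(v)\mathfrak A^{-1}\big).$$
Thus $F(v)$ is prime exactly when $\xi(v)\mathfrak A^{-1}$ is a prime ideal of relative degree 1.

For fixed $x'$, the values $\xi(v)$ with $v\in T\mathcal B$ are the points of a convex set that lie in a coset of a fixed subgroup of finite index in $\mathfrak A$. Choose $m$ such that this subgroup contains $m\mathfrak A$. Primes of relative degree 2 contribute $O(X^{1/2}\mathcal L^{O(1)})$ for each $x'$.

We apply Mitsui's theorem (Theorem 4.3) in $E$ to the classes modulo $m\mathfrak A$, and sum over $x'$. The reduced classes are those with $(F(v),m)=1$. Hence the mean value of $\vartheta(F(v))$ tends to
$$\frac1{\rho_E}\prod_{\mathfrak p\mid m}\frac{1-\omega(\mathfrak p)}{\prod_{\mathfrak P\mid\mathfrak p}(1-1/\mathrm N\mathfrak P)},\tag{2.1}$$
where $\rho_E$ is the residue of $\zeta_E$.

For $\mathfrak p\nmid m$ the values $\xi(v)$ are equidistributed in $\mathfrak A/\mathfrak p\mathfrak A$, so the corresponding factor equals 1. Let $\chi_E$ be the quadratic character of $E/K$. The denominator in (2.1) is $(1-1/\mathrm N\mathfrak p)(1-\chi_E(\mathfrak p)/\mathrm N\mathfrak p)$, and $\rho_E=\rho L(1,\chi_E)$. So (2.1) equals $\mathfrak S(F)/\rho$. ∎

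### 2.3. The parabolic case

We need an exponential sum estimate, also proved in Section 4.

**Lemma 2.2.** *Let $s$ be a smooth branch of $t\mapsto\sqrt{t/\lambda}$ on an open subset of $K_\infty^\times$, with values in $K_\infty^\times$. Let $V$ be smooth with compact support in that subset. Fix $h\in K^\times$ and a class $a$ modulo $m$. Then*
$$\sum_{\alpha\equiv a\ (m)}\vartheta(\alpha)V(\alpha/T^2)\,e\big(T\operatorname{Tr}(h\,s(\alpha/T^2))\big)=o(X).$$
*The same holds with $1$ in place of $\vartheta$.*

Let $F=\lambda x_1^2+x_2$, and take $m$ as in Section 2.1. Translating $x_2$ by $m\mathcal O$ shows that $\omega(\mathfrak p)=1/\mathrm N\mathfrak p$ for $\mathfrak p\nmid m$. So $\mathfrak S(F)/\rho$ is the mean value of $\Lambda_m(F(v))$.

Split the lattice into cosets on which $x_1\in c_1+m'\mathcal O$ and $x_2\in c_2+m\mathcal O$. We take $m'$ sufficiently divisible that $F$ lies in a single class $a$ modulo $m$ on each coset. After smoothing, it suffices to prove
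$$\sum_{\alpha\equiv a\ (m)}(\vartheta-\Lambda_m)(\alpha)R(\alpha)=o(X),\qquad R(\alpha)=\sum_{x\in c_1+m'\mathcal O}\phi_1\Big(\frac xT\Big)\phi_2\Big(\frac{\alpha-\lambda x^2}T\Big).\tag{2.2}$$
Here $\phi_1,\phi_2$ are smooth with compact support, and $\phi_1$ is supported in a small ball in $K_\infty^\times$.

Let $s$ be the inverse of $x\mapsto\lambda x^2$ near this ball, and put $t=\alpha/T^2$. The nonzero terms of $R(\alpha)$ have $x=Ts(t)+O(1)$, and for such $x$
$$\frac{\alpha-\lambda x^2}T=2\lambda s(t)\,(Ts(t)-x)+O(1/T).$$
Poisson summation in $x$ therefore gives
$$R(\alpha)=\sum_hV_h(t)\,e\big(T\operatorname{Tr}(h\,s(t))\big)+O\big(T^{-1}\mathbf 1_{\|t\|\ll1}\big).$$
Here $h$ runs over a fractional ideal. The $V_h$ are smooth, independent of $T$, supported in a common compact set, and satisfy $\sum_h\sup|V_h|<\infty$.

The term $h=0$ contributes $o(X)$ to (2.2) by Theorem 4.3. Each other term contributes $o(X)$ by Lemma 2.2. Theorem 4.3 also bounds every term by $O(X\sup|V_h|)$, so (2.2) follows by dominated convergence. ∎

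## 3. Proof of the generic case

### 3.1. Reduction to a shifted norm form

Write $G=\lambda N_{E/K}(\xi)$. Here $E$ is a quadratic extension of $K$ or $E=K\times K$, and $(x_1,x_2)\mapsto\xi$ is a linear isomorphism $K^2\to E$. For a suitable $m$, the lattice is a finite union of products of a coset $\xi_0+m\mathcal O_E$ with a lattice coset in the variables $x'$.

Let $S$ consist of the infinite places and all places above a finite set of rational primes. We take it so large that:

- $m$ and $\lambda$ are $S$-units, and the $\xi_0$ are $S$-integral;
- $E/K$ is unramified outside $S$;
- every ideal of the rings of $S$-integers $\mathcal O_S$ and $\mathcal O_{E,S}$ is principal.

We identify ideals of $\mathcal O_S$ with ideals of $\mathcal O$ prime to $S$. Put $K_S=\prod_{v\in S}K_v$ and $E_S=E\otimes_KK_S$. On these spaces, division by $T$ affects only the infinite places, and smooth functions are locally constant at the finite places.

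**Proposition 3.1.** *Fix $\phi\in C_c^\infty(E_S^\times)$. Uniformly for nonzero $\kappa\in\mathcal O_S$ with bounded denominator and $\|\kappa\|\ll T^2$,*
$$\sum_{\xi\in\mathcal O_{E,S}}\phi(\xi/T)\,f\big(\lambda N_{E/K}(\xi)+\kappa\big)\ll X\mathcal L^{-1/25}.$$

We first deduce the main theorems.

*Proof of Theorem 1.2 in the generic case.* By Lemma 2.1 we must show that $\sum f(F(v))=o(\mathfrak S(F)T^{kn})$, and we may take the region to be a box. The non-invertible elements of $E_S$ form a closed null set. So we may replace the box condition and the congruence condition on $\xi$ by a weight $\phi(\xi/T)$ with $\phi\in C_c^\infty(E_S^\times)$.

The points with $F_2(x')=0$ contribute $O(T^{(k-1)n}\mathcal L)$. For each of the $O(T^{(k-2)n})$ other values of $x'$, apply Proposition 3.1 with $\kappa=F_2(x')$. The total is $O(T^{kn}\mathcal L^{-1/25})$, which suffices since $\mathfrak S(F)\ge\mathcal L^{-o(1)}$. ∎

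*Proof of Theorem 1.3.* With $\kappa=\nu$, the same argument proves (1.1) for $F=\nu-x_1^2-x_2^2$, uniformly in $0<\|\nu\|\ll T^2$.

Multiplying $\nu$ by the square of a unit changes neither the weighted number of representations nor the singular series. We may therefore assume that all conjugates of $\nu$ have absolute value $\asymp T^2$, where $T^{2n}=\mathrm N\nu$. If $\mathcal B$ is a small fixed ball about the origin, then $F$ is totally positive on $T\mathcal B$. This proves the first assertion.

If $K$ is totally real, $F$ is totally positive exactly on a product of $n$ discs, of normalized volume $\pi^n\mathrm N\nu/d_K$. The radii divided by $T$ lie in a compact subset of $(0,\infty)$. To any prescribed accuracy, these regions can be approximated from inside and outside by dilates of finitely many fixed sets $\mathcal B$. The asymptotic formula follows. ∎

### 3.2. Three estimates

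Fix a compact set $\Omega\subset K_S^\times$, let $\kappa$ be as in Proposition 3.1, and put
$$\mathcal A=\{\alpha\in\mathcal O:(\alpha-\kappa)/T^2\in\Omega\},\qquad \mathfrak n_\alpha=(\alpha-\kappa)\mathcal O_S .$$
Write $|\cdot|_S$ for the product of the normalized absolute values at the places of $S$. For $\alpha\in\mathcal A$, the product formula gives
$$w_\alpha:=\tfrac12\log\mathrm N\mathfrak n_\alpha=\tfrac12\mathcal L+\tfrac12\log\big|(\alpha-\kappa)/T^2\big|_S=\tfrac12\mathcal L+O(1).\tag{3.1}$$

All Hecke characters below are unitary, unramified outside $S$, and of bounded conductor. We view them as characters of $K_S^\times/\mathcal O_S^\times$ or $E_S^\times/\mathcal O_{E,S}^\times$, and evaluate them at an ideal by choosing a generator. For such a character $\eta$, let $\|\eta\|$ be 1 plus the size of its archimedean parameters.

Put $\sigma=1+1/\log z$. If $\eta$ is not of the form $\mathrm N^{it_0}$, the convexity bound [IK, Chapter 5] gives the first of the estimates
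$$L(\sigma+it,\eta)\ll(\|\eta\|+|t|)^{O(1)},\qquad \zeta_K(\sigma+it)\ll|t|^{-1}+(1+|t|)^{O(1)}.\tag{3.2}$$
The second is the corresponding bound in the presence of the pole.

The first lemma treats small divisors of $\mathfrak n_\alpha$.

**Lemma 3.2.** *Let $V$ range over the functions supported in $\Omega$ that are invariant under a fixed open subgroup of the units at the finite places of $S$, and whose supremum and archimedean Lipschitz constant are at most 1. There is a constant $B$ such that*
$$\sum_{\mathrm N\mathfrak d\le X^{1/2}\mathcal L^{-B}}\ \sup_V\Big|\sum_{\substack{\alpha\in\mathcal A\\ \mathfrak d\mid\mathfrak n_\alpha}}f(\alpha)V\Big(\frac{\alpha-\kappa}{T^2}\Big)\Big|\ll\frac X{\mathcal L}.$$

The second treats the cuspidal terms. When $E$ is a field, let $\iota$ be its nontrivial automorphism over $K$. For a Hecke character $\psi$ of $E$ put
$$a_\psi(\mathfrak n)=\sum_{N_{E/K}\mathfrak A=\mathfrak n}\psi(\mathfrak A).$$

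**Lemma 3.3.** *If $E$ is a field and $\psi\ne\psi\circ\iota$, then*
$$\sum_{\alpha\in\mathcal A}|f(\alpha)a_\psi(\mathfrak n_\alpha)|\ll\|\psi\|^{O(1)}X\mathcal L^{-1/4}.$$

The third treats divisors near the square root. For a Hecke character $\eta$ of $K$ and a function $W$ on $\mathbb R$, put
$$D_W(\mathfrak n,w)=\sum_{\mathfrak d\mid\mathfrak n}\eta(\mathfrak d)W(\log\mathrm N\mathfrak d-w),\qquad \widehat W(t)=\int W(w)e^{itw}\,dw.$$

**Lemma 3.4.** *Let $W$ be smooth and supported in $[-\mathcal L/20,\mathcal L/20]$. Put*
$$J_1=\int(|W|+|W'|),\qquad J_2=\Big(\int(1+t^2)\,\big|\widehat W(t)L(\sigma+it,\eta)\big|^2dt\Big)^{1/2}.$$
*Then, uniformly in $W$ and $\eta$,*
$$\sum_{\alpha\in\mathcal A}|f(\alpha)D_W(\mathfrak n_\alpha,w_\alpha)|\ll(J_1+J_2)\,X\mathcal L^{-1/20}.$$

These three lemmas are proved in Section 5.

### 3.3. Proof of Proposition 3.1

The group $\mathcal O_S^\times$ is discrete in $K_S^\times$. By a partition of unity, we may assume that $\lambda N_{E/K}(\operatorname{supp}\phi)$ lies in the interior of a compact set $\Omega$ with $\Omega\Omega^{-1}\cap\mathcal O_S^\times=\{1\}$. Choose a smooth $V$ supported in $\Omega$ and equal to 1 on $\lambda N_{E/K}(\operatorname{supp}\phi)$. Let
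$$\Phi(\xi)=\sum_{\varepsilon\in\mathcal O_{E,S}^\times}\phi(\varepsilon\xi).$$
Writing $\xi_{\mathfrak A}$ for a generator of $\mathfrak A$, the sum in the proposition equals
$$\sum_{\alpha\in\mathcal A}f(\alpha)V\Big(\frac{\alpha-\kappa}{T^2}\Big)\sum_{N_{E/K}\mathfrak A=\mathfrak n_\alpha}\Phi(\xi_{\mathfrak A}/T).\tag{3.3}$$
Indeed, suppose that $\xi$ generates one of these ideals and $\phi(\xi/T)\ne0$. Then $\lambda N_{E/K}(\xi)/(\alpha-\kappa)$ is an $S$-unit in $\Omega\Omega^{-1}$, so it equals 1.

The function $\Phi$ is invariant under a compact open subgroup at the finite places. It is thus a smooth compactly supported function on an abelian Lie group, and Fourier inversion gives
$$\Phi(\xi_{\mathfrak A}/T)=\int\widehat\Phi(\psi)\,\psi(T)^{-1}\psi(\mathfrak A)\,d\psi .$$
The integral is over Hecke characters of bounded conductor, and $\int|\widehat\Phi(\psi)|\,\|\psi\|^j\,d\psi<\infty$ for every $j$. It suffices to bound the contribution of each $\psi$ to (3.3) by $\|\psi\|^{O(1)}X\mathcal L^{-1/25}$.

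**Case 1: $E$ is a field and $\psi\ne\psi\circ\iota$.** The bound follows from Lemma 3.3.

**Case 2: $E$ is a field and $\psi=\psi\circ\iota$.** By Hilbert's Theorem 90 for idele classes, $\psi=\eta_2\circ N_{E/K}$ for a Hecke character $\eta_2$ of $K$. It has bounded conductor, is unramified outside $S$, and satisfies $\|\eta_2\|\ll\|\psi\|$. Hence $a_\psi(\mathfrak n)=\eta_2(\mathfrak n)\sum_{\mathfrak d\mid\mathfrak n}\chi_E(\mathfrak d)$.

Fix a smooth $H$ with $H(w)+H(-w)=1$ and $H(w)=0$ for $w\ge1$. Pairing $\mathfrak d$ with $\mathfrak n_\alpha/\mathfrak d$ gives
$$a_\psi(\mathfrak n_\alpha)=\eta_2(\mathfrak n_\alpha)\big(1+\chi_E(\mathfrak n_\alpha)\big)D_H(\mathfrak n_\alpha,w_\alpha),\qquad\text{with }\eta=\chi_E.$$

**Case 3: $E=K\times K$.** Now $\mathfrak A=(\mathfrak d,\mathfrak n_\alpha/\mathfrak d)$, and the nonzero terms of (3.3) have $\log\mathrm N\mathfrak d-w_\alpha=O(1)$. Before applying Fourier inversion, insert the factor $H(\log\mathrm N\mathfrak d-w_\alpha)$, where $H\in C_c^\infty(\mathbb R)$ equals 1 on a sufficiently long fixed interval. The inner sum belonging to $\psi=(\eta_1,\eta_2)$ is then
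$$\eta_2(\mathfrak n_\alpha)D_H(\mathfrak n_\alpha,w_\alpha),\qquad\text{with }\eta=\eta_1/\eta_2.$$
If $\eta=\mathrm N^{it_0}$, replace $\eta$ by 1, $H(w)$ by $e^{it_0w}H(w)$, and $\eta_2$ by $\eta_2\mathrm N^{it_0/2}$. This does not change the expression, and $|t_0|\ll\|\psi\|$.

We finish Cases 2 and 3 together. The factors $\eta_2(\mathfrak n_\alpha)$ and $\chi_E(\mathfrak n_\alpha)$ are characters of $\alpha-\kappa\in K_S^\times$, so they can be absorbed into $V$. It remains to bound
$$\sum_{\alpha\in\mathcal A}f(\alpha)V_1\Big(\frac{\alpha-\kappa}{T^2}\Big)D_H(\mathfrak n_\alpha,w_\alpha),\tag{3.4}$$
where $V_1$ is bounded and has Lipschitz constant $O(\|\psi\|)$. Put $b=(B+1)\log\mathcal L$ and write
$$H(w)=H(w+b)+W(w).$$

The term $H(w+b)$ involves only divisors with $\mathrm N\mathfrak d\le X^{1/2}\mathcal L^{-B}$. By (3.1), for each $\mathfrak d$ its weight is a smooth function of $(\alpha-\kappa)/T^2$. Lemma 3.2 bounds its contribution by $\|\psi\|^{O(1)}X/\mathcal L$.

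The function $W$ is supported in $[-b-O(1),O(1)]$ and has $J_1\ll b\|\psi\|$. From $W'=H'-H'(\cdot+b)$ we get
$$|\widehat W(t)|\le b\,|\widehat{H'}(t)|.$$
The character $\eta$ can be trivial only in Case 3. There $|\widehat{H'}(t)|=|t\,\widehat H(t)|$, which cancels the term $|t|^{-1}$ in (3.2). So $J_2\ll b\|\psi\|^{O(1)}$ in both cases. By Lemma 3.4, $W$ contributes $O(b\|\psi\|^{O(1)}X\mathcal L^{-1/20})$ to (3.4). This completes the proof. ∎

## 4. Preliminary lemmas

### 4.1. Lemmas from sieve theory

**Lemma 4.1.** *Let $\mathfrak q$ be an ideal and $Y\ge\mathrm N\mathfrak q^{1/n}$. A convex set $\mathcal C\subset\{v\in K_\infty^k:\|v\|\le Y\}$ contains*
$$\frac{\operatorname{vol}(\mathcal C)}{\mathrm N\mathfrak q^k}+O\Big(\big(Y/\mathrm N\mathfrak q^{1/n}\big)^{kn-1}\Big)$$
*points of each class modulo $\mathfrak q$. The same holds, with an integral in place of the volume, for a weight $V(v/Y)$, where $V$ is supported in the unit ball and has Lipschitz constant $O(1)$.*

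*Proof.* The ideal $\mathfrak q$ has a $\mathbb Z$-basis of elements of size $O(\mathrm N\mathfrak q^{1/n})$. Tile the space by translates of the corresponding parallelepiped and compare the sum with the integral. ∎

**Theorem 4.2 (Fundamental lemma).** *Consider a finite set with nonnegative weights, and subsets $\mathcal E_p$ for $p\le y$. Suppose that for squarefree $d$ composed of these primes, $\bigcap_{p\mid d}\mathcal E_p$ has weight $Mg(d)+r_d$. Here $g$ is multiplicative, and $0\le g(p)\le\min(c/p,1-1/c)$ for a constant $c>1$. Then for $s\ge2$, the elements lying in no $\mathcal E_p$ have weight*
$$M\prod_{p\le y}(1-g(p))\,\big(1+O_c(s^{-s/2})\big)+O\Big(\sum_{d\le y^s}|r_d|\Big).$$

*Proof.* For divisibility conditions see [Ko, Chapters 18 and 19]. The general case follows by labelling each element with the product of the primes $p$ for which it lies in $\mathcal E_p$, as in [Ki, §4.1]. ∎

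We always take $y^s=T^{1/10}$. In each application Lemma 4.1 gives $r_d\ll dMT^{-1/3}$, so the remainders total $O(MT^{-1/10})$. When $y=z$ we have $s=u/(20n)$, and by (1.2) the whole relative error is $O(\mathcal L^{-A})$ for every $A$.

*Proof of Lemma 2.1.* Since $F$ has no fixed prime divisor, $\omega(\mathfrak p)\le\min(2/\mathrm N\mathfrak p,\,1-\mathrm N\mathfrak p^{-k})$.

If $F$ is fixed and absolutely irreducible, the Lang–Weil estimate gives $\omega(\mathfrak p)=1/\mathrm N\mathfrak p+O(\mathrm N\mathfrak p^{-3/2})$. Any other admissible $F$ belongs to the norm form case, where $\omega(\mathfrak p)=(1+\chi_E(\mathfrak p))/\mathrm N\mathfrak p+O(\mathrm N\mathfrak p^{-2})$. In both cases $\mathfrak S(F)$ converges to a positive number.

For $F=\nu-x_1^2-x_2^2$, the Euler factor is $1+O(\mathrm N\mathfrak p^{-2})$ if $\mathfrak p\nmid2\nu$, and $1+O(1/\mathrm N\mathfrak p)$ otherwise. Hence $\mathfrak S(F)\gg(\log\mathcal L)^{-O(1)}$. In all cases, the partial product over $p\le y$ is asymptotic to $\mathfrak S(F)$, uniformly for $y\ge z$.

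Let $\mathcal E_p$ be the set of $v$ with $p\mid\mathrm NF(v)$. Then $1-g(p)=\prod_{\mathfrak p\mid p}(1-\omega(\mathfrak p))$ and $r_d\ll dT^{kn-1}$. Theorem 4.2 with $y=z$ gives part 1. Applying it in the class $v_0$, with the fixed primes omitted, gives part 2 for $\Lambda_P$.

For $\vartheta$ we do the same with $y=T^{1/20}$, using $\vartheta\ll\mathcal L$ and Mertens' theorem for $K$. Prime values lying above some $p\le y$ contribute $O(yT^{(k-1)n}\mathcal L^{O(1)})$, which is negligible. ∎

### 4.2. Lemmas on prime elements

**Theorem 4.3 (Mitsui [Mi]; see also [Ka1]).** *Fix a fractional ideal $\mathfrak a$ and $A>0$. Let $\mathcal C\subset\{\alpha\in K_\infty:\|\alpha\|\le Y\}$ be convex, let $\mathrm N\mathfrak q\le(\log Y)^A$, and let $a$ generate the $\mathcal O$-module $\mathfrak a/\mathfrak q\mathfrak a$. Then*
$$\sum_{\substack{\alpha\in\mathcal C\cap(a+\mathfrak q\mathfrak a)\\ \alpha\mathfrak a^{-1}\text{ prime}}}\log\mathrm N(\alpha\mathfrak a^{-1})=\frac{\operatorname{vol}(\mathcal C)}{\rho\,\varphi(\mathfrak q)\,\mathrm N\mathfrak a}+O\Big(\frac{Y^n}{(\log Y)^A}\Big).$$

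We also need Vaughan's identity in a form adapted to elements.

**Lemma 4.4.** *Let $\Psi$ be a bounded function on $\mathcal O$, supported where $\|\alpha\|\ll T^2$ and $\mathrm N\alpha>X^{1/10}$. Up to an error $O(X^{1/2}\mathcal L^{O(1)})$, the sum $\sum\vartheta(\alpha)\Psi(\alpha)$ is a sum of $O(\mathcal L)$ expressions*
$$\sum_{\beta\in\mathfrak k}\ \sum_{\gamma\in\mathfrak k^{-1}}b_\beta c_\gamma\Psi(\beta\gamma).$$
*Here $\mathfrak k$ belongs to a fixed finite set of ideals, $b_\beta,c_\gamma\ll\mathcal L$, and all conjugates of $\beta$ have absolute value $\asymp Z$. Each expression is of one of two types:*

- *Type I: $Z\ll T^{2/5}$, and $c_\gamma=1$ or $c_\gamma=\log\mathrm N(\gamma\mathfrak k)$.*
- *Type II: $T^{1/5}\ll Z\ll T^{9/5}$.*

*Proof.* The stated error allows us to replace $\vartheta$ by the von Mangoldt function $\Lambda$ of $K$. With $U=X^{1/10}$, on ideals of norm greater than $U$ we have
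$$\Lambda=\mu_{\le U}*\log\mathrm N-(\mu_{\le U}*\Lambda_{\le U})*1+\mu_{>U}*(\Lambda_{>U}*1).$$
Each term is a sum over factorizations $\alpha\mathcal O=\mathfrak b\mathfrak c$, with both coefficients $O(\mathcal L)$.

Split according to the ideal class of $\mathfrak b$ and the dyadic size of its norm. Write $\mathfrak b=\beta\mathfrak k^{-1}$ with $\mathfrak k$ a fixed class representative. By the unit theorem we may choose one such $\beta$ for each $\mathfrak b$ with conjugates of comparable size. Then $\gamma=\alpha/\beta$ runs over $\mathfrak k^{-1}$. ∎

*Proof of Lemma 2.2.* Poisson summation and repeated integration by parts give the following estimate. Let $\gamma$ run over a coset of a fixed lattice. Let $V_1$ have bounded support, let $V_1$ and the real function $\Theta$ have bounded derivatives of each order, and suppose $|\nabla\Theta|\gg1$ on the support of $V_1$. If $T^c\ll H\ll YT^{-c}$ for a fixed $c>0$, then
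$$\sum_\gamma V_1(\gamma/Y)\,e(H\Theta(\gamma/Y))\ll_jY^nT^{-j}\quad\text{for every }j.\tag{4.1}$$

The function $\operatorname{Tr}(h\,s(t))$ has no critical points. So (4.1) proves the assertion with 1 in place of $\vartheta$.

For $\vartheta$, apply Lemma 4.4. Fix $\beta$ modulo $m\mathfrak k$ and $\gamma$ modulo $m\mathfrak k^{-1}$ to remove the congruence condition. Put $Y=T^2/Z$. The Type I sums are negligible by (4.1) with $H=T$, since $Y\gg T^{8/5}$.

In a Type II sum, the support of $V$ forces all conjugates of $\gamma$ to have size $\asymp Y$. By symmetry we may assume $Z\ll T$. Split the range of $\beta$ into cubes of side $T^{1/10}$, and for each cube apply Cauchy–Schwarz in $\gamma$. A pair $\beta,\beta'$ in one cube produces the phase
$$T\operatorname{Tr}\Big(h\big(1-\sqrt{\beta'/\beta}\big)\,s(\beta\gamma/T^2)\Big),$$
where the square root is near 1. This has the shape required in (4.1), with $H=T\|\beta-\beta'\|/Z\ll YT^{-9/10}$. So pairs with $\|\beta-\beta'\|\ge T^{1/20}$ are negligible.

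The remaining pairs form a proportion $O(T^{-n/20})$ of all pairs. Hence the Type II sum is $O(XT^{-n/40}\mathcal L^2)$. ∎

We now prove the Bombieri–Vinogradov theorem in the form we need. The method is the classical one. We include it because we require the full range of moduli for fields with complex places.

**Lemma 4.5.** *For all $A,C>0$ there is a $B$ such that*
$$\sum_{\mathrm N\mathfrak q\le X^{1/2}\mathcal L^{-B}}\ \max_{a:\ (a,\mathfrak q)\text{ smooth}}\ \sup_V\Big|\sum_{\alpha\equiv a\ (\mathfrak q)}f(\alpha)V(\alpha/T^2)\Big|\ll X\mathcal L^{-A}.$$
*Here $V$ ranges over functions supported in $\{t\in K_\infty:\|t\|\le C\}$ with supremum and Lipschitz constant at most 1.*

*Proof.* Put $\epsilon=\mathcal L^{-A-2}$. Take a smooth partition of unity on $K_\infty$ by translates of a nonnegative bump of width $\asymp\epsilon$. Replace $V$ by a constant on each bump, and discard the bumps that come within $\epsilon$ of $K_\infty\setminus K_\infty^\times$. By Lemma 4.1 the total cost is
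$$\ll\sum_{\mathfrak q}\epsilon\mathcal LX/\mathrm N\mathfrak q\ll X\mathcal L^{-A}.$$
There remain $\mathcal L^{O(1)}$ bumps. It suffices to save an arbitrary power of $\mathcal L$ for one of them, which we again call $V$. Exponents $O(1)$ below may depend on $A$, but not on $B$.

On the support we have $\mathrm N\alpha\ge\epsilon^nX$. If $(a,\mathfrak q)$ is smooth and nontrivial, both $\vartheta$ and $\Lambda_P$ therefore vanish on the terms of the sum. So let $(a,\mathfrak q)=1$. Theorem 4.2, with $1-g(p)=\prod_{\mathfrak p\mid p,\ \mathfrak p\nmid\mathfrak q}(1-1/\mathrm N\mathfrak p)$, gives
$$\sum_{\alpha\equiv a\ (\mathfrak q)}\Lambda_P(\alpha)V(\alpha/T^2)=\frac{X\int V}{\rho\,\varphi(\mathfrak q)}\big(1+O_j(\mathcal L^{-j})\big)\tag{4.2}$$
for every $j$. Here we used that the rough primes dividing $\mathfrak q$ affect $\varphi(\mathfrak q)/\mathrm N\mathfrak q$ by a factor $1+O(\mathcal L/z)$.

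For a character $\chi$ of $(\mathcal O/\mathfrak q)^\times$ put $\vartheta(\chi)=\sum\vartheta(\alpha)\chi(\alpha)V(\alpha/T^2)$. This depends only on the primitive character inducing $\chi$. Apply Theorem 4.3 on small boxes. It shows that the principal character gives the main term of (4.2), and that the other characters with conductor of norm at most $\mathcal L^B$ are negligible.

Passing to primitive characters costs a factor $O(\mathcal L)$. So it is enough to prove, for $\mathcal L^B\le R\le X^{1/2}\mathcal L^{-B}$, that
$$\sum_{R<\mathrm N\mathfrak q\le2R}\frac1{\varphi(\mathfrak q)}\sum_{\chi\text{ primitive}}|\vartheta(\chi)|\ll\big(RX^{1/2}+X^{19/20}+X/R\big)\mathcal L^{O(1)}.\tag{4.3}$$

Apply Lemma 4.4. Its error term contributes $RX^{1/2}\mathcal L^{O(1)}$. For each $\mathfrak q$ choose $\theta\in K^\times$ that generates $\mathfrak k$ locally at the primes dividing $\mathfrak q$. Then $\chi(\beta\gamma)=\chi(\beta/\theta)\chi(\gamma\theta)$.

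In a Type I sum, $\chi(\gamma\theta)$ is periodic modulo $\mathfrak q\mathfrak k^{-1}$ and has mean zero. Its frequencies have size $\gg\mathrm N\mathfrak q^{-1/n}\gg1/T$, while the weight on $\gamma$ is smooth at scale $\gg\epsilon T^{8/5}$. By Poisson summation these sums are negligible.

For Type II sums we use the large sieve inequality
$$\sum_{\mathrm N\mathfrak q\le2R}\frac{\mathrm N\mathfrak q}{\varphi(\mathfrak q)}\sum_{\chi\text{ primitive}}\Big|\sum_{\beta\in\mathfrak k,\ \|\beta\|\le Y}b_\beta\chi(\beta/\theta)\Big|^2\ll(R^2+Y^n)\sum|b_\beta|^2,\tag{4.4}$$
and its analogue for $\mathfrak k^{-1}$. To obtain it, use Gauss sums to bound the left side by the corresponding sum over additive characters of $\mathfrak k$ with conductor of norm at most $2R$. The difference of two distinct frequencies is a nonzero element of a fractional ideal of norm $\gg R^{-2}$, so it has size $\gg R^{-2/n}$. The $n$-dimensional large sieve [Hu1] has constant $O((Y+\delta^{-1})^n)$ for $\delta$-spaced frequencies, which gives (4.4).

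Separate $\beta$ and $\gamma$ in $V(\beta\gamma/T^2)$ by Fourier inversion on $K_\infty^\times$, at a cost $\epsilon^{-O(1)}$. By Cauchy–Schwarz and (4.4), a Type II sum contributes
$$\ll R^{-1}(R^2+Z^n)^{1/2}(R^2+X/Z^n)^{1/2}X^{1/2}\mathcal L^{O(1)}.$$
Since $X^{1/10}\ll Z^n\ll X^{9/10}$, this proves (4.3). ∎

## 5. Divisors of shifted prime elements

We keep the notation of Section 3.2. All ideals in the sums below are prime to $S$.

### 5.1. Small divisors

*Proof of Lemma 3.2.* The finite component of the weight depends only on $\alpha$ modulo a fixed integer $m_1$ supported on $S$. After fixing this class, the condition $\mathfrak d\mid\mathfrak n_\alpha$ places $\alpha$ in one class $a$ modulo $m_1\mathfrak d$. The ideal $(a,m_1\mathfrak d)$ is smooth unless $\mathfrak d$ is divisible by a rough prime dividing $\kappa$. Apart from these exceptions, Lemma 4.5 applies.

Since $\kappa\ne0$, it has $O(\mathcal L)$ rough prime factors, each of norm greater than $z$. By Lemma 4.1 the exceptional $\mathfrak d$ contribute $O(X\mathcal L^3/z)$. ∎

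### 5.2. Separating the small primes

Let $\mathfrak s_\alpha$ be the largest smooth divisor of $\mathfrak n_\alpha$. Let $\mathcal A^*$ be the set of rough $\alpha\in\mathcal A$ with $\mathrm N\mathfrak s_\alpha\le X^{1/5}$.

**Lemma 5.1.** *For every $A>0$,*
$$\sum_{\alpha\in\mathcal A\setminus\mathcal A^*}|f(\alpha)|\,\tau(\mathfrak n_\alpha)\ll X\mathcal L^{-A}.$$

*Proof.* If $\alpha$ is not rough and $f(\alpha)\ne0$, then $\alpha$ generates a prime dividing $P$. These $\alpha$ contribute $X^{o(1)}$.

If $\mathrm N\mathfrak s_\alpha>X^{1/5}$, then $\mathfrak n_\alpha$ has a smooth divisor with norm in $(X^{1/5},X^{1/5}z^n]$. Put $\delta=\log u/\log z$. By Lemma 4.1 and Rankin's trick, the number of such $\alpha$ is
$$\ll X^{1-\delta/5}\prod_{p\le z}(1-p^{\delta-1})^{-n}\ll Xu^{-u/5}\mathcal L^{O(1)}.$$
The last step uses $p^\delta\le1+u\log p/\log z$ for $p\le z$.

Each ideal arises as $\mathfrak n_\alpha$ for $O(1)$ elements of $\mathcal A$, so $\sum_{\alpha\in\mathcal A}\tau(\mathfrak n_\alpha)^2\ll X\mathcal L^3$. The lemma follows from $f\ll\mathcal L$, Cauchy–Schwarz and (1.2). ∎

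**Lemma 5.2.** *Uniformly for smooth $\mathfrak s$ and rough $\mathfrak r$ with $\mathrm N(\mathfrak s\mathfrak r)\le X^{4/5}$,*
$$\sum_{\substack{\alpha\in\mathcal A^*\\ \mathfrak s_\alpha=\mathfrak s,\ \mathfrak r\mid\mathfrak n_\alpha}}|f(\alpha)|\le\frac{X\mathcal L^{-1+o(1)}}{\mathrm N\mathfrak s\,\mathrm N\mathfrak r}.$$

*Proof.* The elements counted have $\|\alpha\|\ll T^2$ and lie in one class modulo $\mathfrak s\mathfrak r$. We sift this class by the primes $4n<p\le z$ that lie below no place of $S$ and below no prime factor of $\mathfrak s$ or $\kappa$. For every $\mathfrak p$ above such a $p$, the element $\alpha$ avoids the two distinct classes $0$ and $\kappa$ modulo $\mathfrak p$.

Thus Theorem 4.2 applies with
$$1-g(p)=\prod_{\mathfrak p\mid p}\Big(1-\frac2{\mathrm N\mathfrak p}\Big),\qquad M\asymp\frac X{\mathrm N(\mathfrak s\mathfrak r)},\qquad r_d\ll dM^{1-1/n}\ll dMT^{-2/5}.$$
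The omitted primes have product $X^{O(1)}$, so they cost a factor $(\log\mathcal L)^{O(1)}$. The number of $\alpha$ is therefore at most $M\mathcal L^{-2+o(1)}$. Since $f\ll\mathcal L$, the lemma follows. ∎

We will also use the following standard consequence of the Euler product and Mertens' estimates. It holds uniformly for Hecke characters of $K$ or of a fixed extension:
$$\sum_{\mathfrak p\mid P}\frac{\operatorname{Re}\big(\eta(\mathfrak p)\mathrm N\mathfrak p^{-it}\big)}{\mathrm N\mathfrak p}=\log|L(\sigma+it,\eta)|+O(1).\tag{5.1}$$

### 5.3. The cuspidal terms

*Proof of Lemma 3.3.* The function $a_\psi$ is multiplicative and $|a_\psi|\le\tau$. So Lemma 5.1 lets us restrict to $\mathcal A^*$. The ideal $\mathfrak n_\alpha/\mathfrak s_\alpha$ has at most $u+1$ prime factors, which gives $|a_\psi(\mathfrak n_\alpha)|\le\mathcal L^{o(1)}|a_\psi(\mathfrak s_\alpha)|$. By Lemma 5.2 with $\mathfrak r=\mathcal O$, the sum is at most
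$$X\mathcal L^{-1+o(1)}\sum_{\mathfrak s\text{ smooth}}\frac{|a_\psi(\mathfrak s)|}{\mathrm N\mathfrak s}\ll X\mathcal L^{-1+o(1)}\exp\Big(\sum_{\mathfrak p\mid P}\frac{|a_\psi(\mathfrak p)|}{\mathrm N\mathfrak p}\Big).\tag{5.2}$$

Put $\psi'=\psi/(\psi\circ\iota)$. This character is nontrivial, and it is trivial on ideals coming from $K$. Hence it is not of the form $\mathrm N^{it_0}$.

At inert primes $a_\psi(\mathfrak p)=0$. At split primes $|a_\psi(\mathfrak p)|^2=2+\sum_{\mathfrak P\mid\mathfrak p}\psi'(\mathfrak P)$, so
$$|a_\psi(\mathfrak p)|\le\frac{|a_\psi(\mathfrak p)|^2+2}{2\sqrt2}=\sqrt2+\frac1{2\sqrt2}\sum_{\mathfrak P\mid\mathfrak p}\psi'(\mathfrak P).$$
The sum of $1/\mathrm N\mathfrak p$ over split $\mathfrak p\mid P$ is $\frac12\log\log z+O(1)$. By (5.1) and (3.2), the exponential in (5.2) is $O(\mathcal L^{1/\sqrt2}\|\psi\|^{O(1)})$. Since $1-1/\sqrt2>1/4$, the lemma follows. ∎

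### 5.4. Divisors near the square root

*Proof of Lemma 3.4.* We have $|D_W(\mathfrak n,w)|\le J_1\tau(\mathfrak n)$, so we may again restrict to $\mathcal A^*$. Factoring each divisor into its smooth and rough parts gives
$$|D_W(\mathfrak n_\alpha,w_\alpha)|\le\sum_{\substack{\mathfrak r\mid\mathfrak n_\alpha\\ \mathfrak r\text{ rough}}}|D_W(\mathfrak s_\alpha,w_\alpha-\log\mathrm N\mathfrak r)|.$$
By (3.1) and the support of $W$, only ideals with $X^{1/5}\le\mathrm N\mathfrak r\le X^{3/5}$ contribute. Lemma 5.2 now bounds our sum by
$$X\mathcal L^{-1+o(1)}\sum_{\mathfrak s}\frac1{\mathrm N\mathfrak s}\sum_{\mathfrak r}\frac1{\mathrm N\mathfrak r}\ \sup_{w=\mathcal L/2+O(1)}|D_W(\mathfrak s,w-\log\mathrm N\mathfrak r)|.\tag{5.3}$$
From here on, $\mathfrak s$ runs over smooth ideals of norm at most $X^{1/5}$.

A positive integer up to $X$ that is coprime to $P$ is the norm of at most $n^u$ ideals. For $Y\gg X^{1/5}$, the interval $[Y,eY]$ contains $O(Y/\log z)$ integers coprime to $P$. Thus on each unit interval of $\log\mathrm N\mathfrak r$ we have $\sum1/\mathrm N\mathfrak r\le\mathcal L^{-1+o(1)}$.

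The supremum of a function $D$ on an interval of length at least 1 is at most the integral of $|D|+|D'|$ over that interval. So (5.3) is at most
$$X\mathcal L^{-2+o(1)}\sum_{\mathfrak s}\frac{I(\mathfrak s)}{\mathrm N\mathfrak s},\qquad I(\mathfrak s)=\int\big(|D_W(\mathfrak s,w)|+|D_{W'}(\mathfrak s,w)|\big)\,dw.\tag{5.4}$$

We estimate two moments of $I$. First, $I(\mathfrak s)\le J_1\tau(\mathfrak s)$, and hence
$$\sum_{\mathfrak s}\frac{I(\mathfrak s)^{1/2}}{\mathrm N\mathfrak s}\ll J_1^{1/2}\mathcal L^{\sqrt2}.\tag{5.5}$$
Second, the integrand in $I(\mathfrak s)$ is supported on an interval of length $O(\mathcal L)$. By Cauchy–Schwarz and Plancherel's formula,
$$I(\mathfrak s)^2\ll\mathcal L\int(1+t^2)|\widehat W(t)|^2\,\Big|\sum_{\mathfrak d\mid\mathfrak s}\eta(\mathfrak d)\mathrm N\mathfrak d^{-it}\Big|^2dt.$$
The last factor is multiplicative in $\mathfrak s$ and bounded by $\tau(\mathfrak s)^2$. At a prime it equals $2+2\operatorname{Re}(\eta(\mathfrak p)\mathrm N\mathfrak p^{-it})$. By (5.1), its sum against $1/\mathrm N\mathfrak s$ is $O(\mathcal L^2|L(\sigma+it,\eta)|^2)$. Therefore
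$$\sum_{\mathfrak s}\frac{I(\mathfrak s)^2}{\mathrm N\mathfrak s}\ll J_2^2\mathcal L^3.\tag{5.6}$$

Hölder's inequality with (5.5) and (5.6) gives
$$\sum_{\mathfrak s}\frac{I(\mathfrak s)}{\mathrm N\mathfrak s}\ll\big(J_2^2\mathcal L^3\big)^{1/3}\big(J_1^{1/2}\mathcal L^{\sqrt2}\big)^{2/3}\le(J_1+J_2)\,\mathcal L^{1+2\sqrt2/3}.$$
Since $1-2\sqrt2/3=0.057\ldots>1/20$, inserting this into (5.4) proves the lemma. ∎

## 6. Further questions

### 6.1. The error term

Proposition 3.1 saves only a small power of $\log T$, because Lemmas 3.3 and 3.4 ignore the sign of $f$. Over $\mathbb Q$, sums of Kloosterman sums give much stronger estimates for related problems [Fo, BFI, ABL]. We expect an arbitrary power of $\log T$ to be attainable over every $K$.

### 6.2. Counting without multiplicity

Theorem 1.2 counts each prime with its number of representations. Let $F$ be a generic admissible polynomial in two variables with anisotropic quadratic part. By analogy with [Iw, JLL], we conjecture that the number of prime elements $\varpi$ represented by $F$ with $\|\varpi\|\le Y$ is asymptotic to $c_FY^n/(\log Y)^{3/2}$ for some $c_F>0$. Our argument does not give this.
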